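\documentclass[a4paper,11pt]{article}
\usepackage{fullpage,amsmath,amsthm,amssymb}
\usepackage{algorithm,algorithmic}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\cut}{cut}
\DeclareMathOperator{\ex}{ex}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\newcommand{\bA}{\boldsymbol A}
\newcommand{\bI}{\boldsymbol I}
\newcommand{\bM}{\boldsymbol M}
\newcommand{\bN}{\boldsymbol N}
\newcommand{\bP}{\boldsymbol P}
\newcommand{\bQ}{\boldsymbol Q}
\newcommand{\bY}{\boldsymbol Y}
\newcommand{\bZ}{\boldsymbol Z}
\newcommand{\ksub}{\kappa_{\rm sub}}
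\newcommand{\kall}{\kappa_{\rm all}}

\title{Optimal ultrasparsifiers of weighted graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An ultrasparsifier approximates the Laplacian of a graph on $n$ vertices by that of a tree with $n/k$ additional edges. We determine the best relative condition number in the worst case, up to absolute constants, for all $1\leq k\leq n$. It is of order $\min(n,k\log 2k)$ if the approximation has to be a reweighted subgraph, and of order $k$ if new edges are allowed. This settles a question going back to Spielman and Teng. The subgraphs are obtained by completing a suitable forest with the one-sided barrier method of Chkifa and Dolbeault.
\end{abstract}

\section{Introduction and main results}

Let $G=(V,E,w)$ be a connected graph with $n\geq2$ vertices, $m$ edges and positive weights. The quadratic form of its Laplacian is the energy
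\[
\cE_G(x)=\sum_{uv\in E}w_{uv}(x_u-x_v)^2,\qquad x\in\R^V.
\]
We want to replace $G$ by a weighted graph $H$ on the same vertices, with few edges, such that
\begin{equation}\label{approx}
\cE_H\leq\cE_G\leq\kappa\,\cE_H.
\end{equation}
Any such $H$ is connected, so it has $n-1+t$ edges for some $t\geq0$. The problem is to find how the condition number $\kappa$ depends on the oversampling $t$.

If $t$ is a constant multiple of $n$, a constant $\kappa$ is achievable. Indeed, Theorem 1.1 of Batson, Spielman and Srivastava \cite{BSS}, with $d=4$, states that
\begin{equation}\label{bss}
\text{\eqref{approx} holds with $\kappa=9$ for a reweighted subgraph $H$ with at most $4(n-1)$ edges.}
\end{equation}
When $k=n/t$ is large, $H$ is called an \emph{ultrasparsifier}. Gaussian elimination reduces a linear system in its Laplacian to a system of size $O(t)$, which makes $H$ a good preconditioner. Spielman and Teng \cite{ST} based their nearly linear time solver on subgraphs with $\kappa\leq k\log^{O(1)}n$, and left open the optimal relation between $\kappa$ and $k$. The power of the logarithm was lowered in \cite{KMP}.

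Kolla, Makarychev, Saberi and Teng \cite{KMST} came close to an answer when $k$ is a power of $n$. Their method, applied with the low-stretch trees of \cite{AN}, yields
\[
\kappa=O(k\log n\log\log n).
\]
For smaller $k$, Jambulapati and Sidford \cite{JS} obtained $\kappa=O(k^2)$, a bound valid for arbitrary sums of rank-one matrices. They also obtained $\kappa=k^{1+o(1)}$ for graphs with polynomially bounded weights, when $k$ exceeds a fixed power of $\log n$. To our knowledge, these are the best published estimates.

Denote by $\kall(n,t)$ the infimum of all $\kappa$ such that every $G$ on $n$ vertices satisfies \eqref{approx} for some $H$ with at most $n-1+t$ edges. Define $\ksub(n,t)$ in the same way, with the requirement from \cite{ST} that all edges of $H$ belong to $E$. Our main result gives the order of both quantities. Throughout, $c$ and $C$ stand for positive absolute constants, and logarithms are natural.

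\begin{theorem}\label{main}
Let $1\leq t\leq n$ and $k=n/t$.
\begin{itemize}
\item For approximation by reweighted subgraphs,
\begin{equation}\label{main_sub}
c\min(n,k\log 2k)\leq\ksub(n,t)\leq C\min(n,k\log 2k).
\end{equation}
\item For approximation by arbitrary graphs on the same vertices,
\begin{equation}\label{main_all}
c\,k\leq\kall(n,t)\leq C\,k.
\end{equation}
\end{itemize}
\end{theorem}

The first upper bound replaces $\log n\log\log n$ by $\log 2k$, and the second shows that the remaining logarithm is due only to the subgraph constraint. The lower bound in \eqref{main_all} is the familiar obstruction given by expanders. A logarithmic loss is already stated to be necessary in \cite{KMST}; here we prove its exact form in the whole range of $t$. Solving for $t$ gives the following reformulation.

\begin{corollary}
For $C\leq\kappa\leq n/C$, the number of additional edges needed in the worst case to achieve \eqref{approx} is of order $n\log\kappa/\kappa$ for subgraphs, and of order $n/\kappa$ for arbitrary graphs.
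\end{corollary}

In the subgraph case, the weights are only modified by a preliminary use of \eqref{bss}. Writing $\cE_A$ for the part of $\cE_G$ carried by a set of edges $A\subset E$, we prove the following.

\begin{theorem}\label{unweighted}
For $1\leq t\leq m$, there exists $A\subset E$ with $|A|\leq n-1+t$ and
\[
\cE_G\leq C\min\Big(m,\frac mt\log\frac{2m}t\Big)\,\cE_A.
\]
\end{theorem}

Our starting point is the work of Chkifa and Dolbeault \cite{CD} on least-squares with minimal oversampling. They observe that only a lower bound on the Gram matrix matters there. They therefore discard the upper potential of \cite{BSS}, move the lower barrier by fixed increments, and control the weights directly. The same applies to a subgraph that keeps its original weights, since the left inequality in \eqref{approx} is then automatic. Started from the zero matrix, their algorithm loses a factor $(1-r^{-1/2})^{-2}$ at oversampling ratio $r$, which is of order $k^2$ for $r=1+1/k$. We start it instead from a forest, and run it for only $t$ steps. Most of the new work lies in the choice of this forest.

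Section~\ref{sec_sampling} turns the completion of a forest into a sampling problem, which is solved in Section~\ref{sec_barrier}. Section~\ref{sec_flow} produces forests from a variational problem. The upper bounds are proved in Section~\ref{sec_upper} and the lower bounds in Section~\ref{sec_lower}. Section~\ref{sec_numerical} shows that the bound $Ck\log2k$ is attained in deterministic polynomial time. Apart from textbook facts, we only rely on \eqref{bss} and on the spectral gap of random regular graphs.

\section{Forests and sampling}\label{sec_sampling}

We use the resistances $r_e=1/w_e$ as edge lengths. Distances in $G$, in an induced subgraph $G[X]$ and in a forest $F$ are denoted by $d_G$, $d_X$ and $d_F$. The degree $\deg v$ is the number of edges at $v$, and $\vol X=\sum_{v\in X}\deg v$, so that $\vol V=2m$. Edges are oriented arbitrarily, and $\nabla_ex=x_u-x_v$ for $e=(u,v)$. All forests are spanning, an isolated vertex counting as a tree.

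Let $F\subset E$ be a forest with at most $q$ trees, each having one root. Denote by $\pi(v)$ the root of the tree of $v$, and let $h(v)=d_F(v,\pi(v))$. Given $B\subset E$ and $x\in\R^V$, consider the vectors
\[
y(x)=\big(\sqrt{w_e}\,\nabla_ex\,\mathbf 1_{e\in B}\big)_{e\in E}\qquad\text{and}\qquad z(x)=\big(\sqrt{w_e}\,\nabla_ex\big)_{e\in F},
\]
with squared euclidean norms $\cE_B(x)$ and $\cE_F(x)$. The vector $y(x\circ\pi)$ lies in a fixed space $U\subset\R^E$ of dimension at most $q$. Moreover, $x_v-x_{\pi(v)}$ is the sum of the terms $\pm\sqrt{r_e}\,z_e(x)$ along the path from $v$ to $\pi(v)$. In the difference of two such sums, common edges cancel. Hence there is a matrix $\bM$ such that
\begin{equation}\label{model}
y(x)\in U+\bM z(x),\qquad \Tr(\bM\bM^\top)\leq\sum_{uv\in B}w_{uv}\big(h(u)+h(v)\big).
\end{equation}

Adding edges to $F$ amounts to sampling coordinates of $y(x)$, with $U$ as the approximation space and $\bM z(x)$ as the residual. We will see that $O(q)$ samples control $\cE_B$, at a cost given by the above trace divided by $q$. Taking $B=E$ would lead to the total stretch of $F$, as in \cite{KMST}. We do better by leaving out of $B$ the edges inside small clusters, and bounding their energy by $\cE_F$ directly.

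\section{Edge selection with a lower barrier}\label{sec_barrier}

Let $1\leq q\leq m$ be integers, $U\subset\R^m$ a subspace of dimension at most $q$, and $\bM$ a matrix with $m$ rows such that $\Tr(\bM\bM^\top)\leq S$, where $S>0$. With $\bQ$ the orthogonal projector onto $U^\perp$, define
\[
\bN=\frac{\bQ\bM\bM^\top\bQ}{4S}+\frac{\bQ}{4m},
\]
and let $\bA_0$ be the pseudo-inverse of $\bN$. For $J\subset\{1,\dots,m\}$, we write $\bP_J$ for the projector onto the coordinates in $J$.

Algorithm~\ref{algo} is a deterministic variant of the algorithm with fixed increments in \cite[Section 4]{CD}. It starts from $\bA_0$, which allows an initial barrier $-2q$ independent of the ambient dimension. It also never selects an index twice, which is what removes the need for an upper potential.

\begin{algorithm}[ht]
\caption{Selection without repetition from an initial matrix}\label{algo}
\begin{algorithmic}
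\STATE {\bf Input:} matrix $\bA_0$, integer $q$.
\STATE $J=\emptyset$, $\ell_0=-2q$
\FOR{$i=1,\dots,12q$}
\STATE Set $\ell_i=\ell_{i-1}+1/4$ and $\bZ_i=(\bA_{i-1}-\ell_i\bI)^{-1}$
\STATE If $\Tr\bZ_i>1$, add to $J$ an index $j\notin J$ maximizing $\displaystyle\gamma_j=\frac{(\bZ_i^2)_{jj}}{1/(4m)+(\bZ_i)_{jj}}$
\STATE Set $\bA_i=\bA_0+4m\bP_J$
\ENDFOR
\STATE {\bf Output:} set $J$.
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{potential}
Every step of the algorithm can be carried out. For $1\leq i\leq12q+1$, the matrix $\bY_i=(\bA_{i-1}-\ell_{i-1}\bI)^{-1}$ is positive definite, with $\Tr\bY_i\leq1$.
\end{lemma}

\begin{proof}
The kernel of $\bA_0$ is $U$, so $\Tr\bY_1\leq q/(2q)+\Tr\bN\leq1$. Assume that the claim holds for some $i\leq12q$. Then $\bY_i^{-1}\succeq\bI$, so $\bZ_i$ exists and $\bY_i\preceq\bZ_i\preceq\frac43\bY_i$. As $\bZ_i-\bY_i=\frac14\bY_i\bZ_i$,
\begin{equation}\label{shift}
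\Tr\bZ_i\leq\Tr\bY_i+\tfrac14\Tr\bZ_i^2.
\end{equation}
If $\Tr\bZ_i\leq1$, then $\bY_{i+1}=\bZ_i$ and we are done. Otherwise, $\Tr\bZ_i\leq(\Tr\bZ_i)^2\leq m\Tr\bZ_i^2$. Before the update of $J$, we have $4m\bP_J\preceq\bA_{i-1}=\bZ_i^{-1}+\ell_i\bI$ with $\ell_i\leq q\leq m$, and therefore
\[
\sum_{j\in J}(\bZ_i^2)_{jj}\leq\frac{\Tr\bZ_i+m\Tr\bZ_i^2}{4m}\leq\frac12\Tr\bZ_i^2.
\]
Thus the numerators of the $\gamma_j$ with $j\notin J$ sum to at least $\frac12\Tr\bZ_i^2>0$, while their denominators sum to at most $\frac14+\frac43<2$. An index can therefore be selected, and it satisfies $\gamma_j\geq\frac14\Tr\bZ_i^2$. By the Sherman--Morrison formula and \eqref{shift}, $\Tr\bY_{i+1}=\Tr\bZ_i-\gamma_j\leq\Tr\bY_i$.
\end{proof}

\begin{proposition}\label{selection}
The output $J$ has at most $12q$ elements, and for all $z$ and all $y\in U+\bM z$,
\[
|y|^2\leq\frac{4S}q|z|^2+\frac{4m}q\sum_{j\in J}y_j^2.
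\]
\end{proposition}

\begin{proof}
Since $\ell_{12q}=q$, Lemma~\ref{potential} gives $\bA_0+4m\bP_J\succ q\bI$. In addition,
\[
\bA_0^{1/2}\bQ\bM\bM^\top\bQ\bA_0^{1/2}\preceq4S\bA_0^{1/2}\bN\bA_0^{1/2}=4S\bQ,
\]
so that $y^\top\bA_0y=|\bA_0^{1/2}\bQ\bM z|^2\leq4S|z|^2$.
\end{proof}

\begin{remark}
Bounds by a residual trace divided by the sample size are known in sampling recovery \cite{DKU,CDKU}, and a result of the same nature is the main tool of \cite{KMST}. The proofs in \cite{CDKU,KMST} use two barriers and produce weighted samples.
\end{remark}

\section{Forests from a periodic flow problem}\label{sec_flow}

It is classical that flows with concave costs concentrate on trees, see \cite{Gi}. We use a cost that is periodic, and concave except near its minima. The second order optimality condition is then a spectral inequality, while the period limits the number of trees.

\begin{proposition}\label{forest}
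Let $K>1$ and $o\in V$. There is a forest $F\subset E$ with fewer than $1+3m/K$ trees such that
\begin{equation}\label{galerkin}
\min_f\cE_G(x-f)\leq K\cE_F(x),\qquad x\in\R^V,
\end{equation}
where $f$ ranges over the functions that are constant on each tree. If $K=12m$, then $F$ is a tree, and
\begin{equation}\label{tree}
\cE_G\leq12m\,\cE_F,\qquad d_F(o,v)\leq2d_G(o,v)\quad\text{for all }v\in V.
\end{equation}
\end{proposition}

\begin{proof}
Let $\psi$ be an even, $2K$-periodic function of class $C^1$ with
\[
\psi'(s)=s\quad\text{on }[-1,1],\qquad\psi'(s)=\frac{K-s}{K-1}\quad\text{on }[1,2K-1].
\]
Among the flows $\theta\in\R^E$ with net outflow $2\deg v$ at every $v\neq o$, we minimize
\[
\Phi(\theta)=\sum_{e\in E}r_e\psi(\theta_e).
\]
These flows form an affine space directed by the circulations, that is, the vectors orthogonal to all gradients. Circulations have a basis of integer vectors, so the minimum is attained by periodicity. Fix a minimizer $\theta$, and set
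\[
F=\{e\in E:\ \operatorname{dist}(\theta_e,2K\Z)>1\}.
\]
For small $s$, the second difference $\psi(\theta_e+s)+\psi(\theta_e-s)-2\psi(\theta_e)$ equals $-s^2/(K-1)$ if $e\in F$, and it is always at most $s^2$. As $\Phi(\theta+\eps\eta)+\Phi(\theta-\eps\eta)\geq2\Phi(\theta)$, we obtain
\begin{equation}\label{second}
\sum_{e\in F}r_e\eta_e^2\leq(K-1)\sum_{e\notin F}r_e\eta_e^2\qquad\text{for every circulation }\eta.
\end{equation}
In particular, $F$ contains no cycle.

Let $X$ be the vertex set of a tree of $F$ not containing $o$. Its outflow $2\vol X$ is carried by at most $\vol X$ edges, none of which is in $F$. Hence the interval $[\vol X,3\vol X]$ contains a multiple of $2K$, and $\vol X\geq2K/3$. These trees have total volume less than $2m$, so there are fewer than $3m/K$ of them.

Next, let $f$ attain the minimum in \eqref{galerkin}, and put $g=x-f$. By optimality of $f$, the flow $\eta_e=w_e\nabla_eg$, defined for $e\notin F$, has zero net outflow from each tree. It therefore extends along $F$ to a circulation $\eta$. Since $\eta$ is orthogonal to $\nabla g$, the Cauchy--Schwarz inequality and \eqref{second} give
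\[
\cE_{E\setminus F}(g)=-\sum_{e\in F}\eta_e\nabla_eg\leq\big((K-1)\cE_{E\setminus F}(g)\big)^{1/2}\cE_F(g)^{1/2}.
\]
As $\cE_F(g)=\cE_F(x)$, this proves \eqref{galerkin}.

Finally, let $K=12m$. Then $F$ is a tree, and \eqref{galerkin} is the first part of \eqref{tree}. Subtracting from $\theta$ multiples of $2K$ along the fundamental cycles changes neither $\Phi$ nor $F$, so we may assume that $|\theta_e|\leq1$ for $e\notin F$. Orient $F$ towards $o$. If $e\in F$ leaves the subtree with vertex set $X$, then $|\theta_e-2\vol X|\leq\vol X-1$. Hence $1<\theta_e\leq6m$ and $\psi'(\theta_e)\geq1/2$. The first order condition says that $r_e\psi'(\theta_e)=\nabla_e\phi$ on $E$, for some $\phi\in\R^V$. Since $|\psi'|\leq1$, we conclude that
\[
\tfrac12d_F(o,v)\leq\phi_v-\phi_o\leq d_G(o,v).\qedhere
\]
\end{proof}

\section{Construction of the ultrasparsifiers}\label{sec_upper}

We begin with subgraphs. The logarithm in \eqref{main_sub} comes from the following form of the region growing argument of \cite{LR}.

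\begin{lemma}\label{sweep}
Let $W\subset V$, and let $\sigma:W\to\R$ satisfy $|\nabla_e\sigma|\leq2r_e$ on the edges of $G[W]$. Put $X_s=\{\sigma\leq s\}$, and let $\cut(s)$ be the total weight of the edges between $X_s$ and $W\setminus X_s$. If $0<\vol X_s\leq\nu$ for $a<s<b$, then
\[
\int_a^b\frac{\cut(s)}{\vol X_s}\,ds\leq2(1+\log\nu).
\]
\end{lemma}

\begin{proof}
An edge $uv$ is cut only for $\sigma(u)\leq s<\sigma(v)$, so it contributes at most $2/\vol X_{\sigma(u)}$. The integral is thus at most $2\sum_u\deg u/\vol X_{\sigma(u)}$, where $u$ ranges over $\bigcup_{a<s<b}X_s$. Listing these vertices by increasing $\sigma$ bounds this by $2\sum_{j\leq\nu}1/j$.
\end{proof}

The next construction sorts the vertices into layers according to their distance to a set of roots, in the spirit of \cite{CKR}, and cuts each layer into the cones of \cite{EEST}. The roots are placed so that every cone has small volume.

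\begin{proposition}\label{decomposition}
Let $1\leq q\leq m$ and $\nu=2m/q$. There exist a rooted forest $F\subset E$ with at most $q$ trees and a set $B\subset E$ such that
\[
\cE_{E\setminus B}\leq\frac{12m}q\,\cE_F\qquad\text{and}\qquad\sum_{uv\in B}w_{uv}\big(h(u)+h(v)\big)\leq600\,m(1+\log\nu).
\]
\end{proposition}

\begin{proof}
\emph{Roots.} Let $\rho(v)$ be the least radius of a closed ball around $v$ with volume at least $\nu$. Go through these balls by increasing radius, keeping each one that is disjoint from those already kept. The set $R$ of kept centers has at most $q$ elements, and $D(v):=d_G(v,R)\leq2\rho(v)$ for all $v$. Consequently,
\begin{equation}\label{small}
\vol\{u:\ d_G(u,v)<D(v)/2\}<\nu,\qquad v\in V.
\end{equation}
For $v\notin R$, fix a neighbor $p(v)$ with $D(v)=r_{vp(v)}+D(p(v))$. We call $w_{uv}(D(u)+D(v))$ the \emph{cost} of the edge $uv$.

\emph{Layers.} Draw $\xi$ uniformly in $[0,1)$, and partition $V\setminus R$ into the sets
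\[
V_i=\{a_i\leq D<a_{i+1}\},\qquad a_i=(5/4)^{i+\xi},\quad i\in\Z.
\]
An edge touching $R$ has cost at most $1$. An edge $e=uv$ with $0<D(u)\leq D(v)$ has cost at most $1+2w_eD(u)$, and it joins different layers with probability at most
\[
\frac{\log(D(v)/D(u))}{\log(5/4)}\leq\frac{9r_e}{2D(u)}.
\]
We can thus fix $\xi$ so that the edges not contained in a layer have total cost at most $10m$.

\emph{Clusters.} We remove clusters from $V_i$ one at a time. The set $W$ of remaining vertices keeps the following property: if $v\in W$ and $p(v)\in V_i$, then $p(v)\in W$. Choose $o\in W$ minimizing $D$, so that $p(o)$ lies in a lower layer or in $R$. On the component of $o$ in $G[W]$, define
\[
\sigma(v)=d_W(o,v)+D(o)-D(v),\qquad X_s=\{\sigma\leq s\},\quad0<s<a_i/4.
\]
The function $\sigma$ vanishes at $o$, and is non-decreasing along shortest paths of $G[W]$ from $o$. Hence $G[X_s]$ is connected, and for $v\in X_s$,
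\begin{equation}\label{radius}
d_{X_s}(o,v)=d_W(o,v)\leq s+D(v)-D(o)<a_i/2\leq D(o)/2.
\end{equation}
By \eqref{small}, $\vol X_s<\nu$. Lemma~\ref{sweep} then provides $s$ such that
\[
\cut(s)\leq8(1+\log\nu)\vol X_s/a_i.
\]
We remove the cluster $X=X_s$, with center $o$. The edges between $X$ and $W\setminus X$ have total cost at most $20(1+\log\nu)\vol X$. If $v\in W$ and $p(v)\in X$, then $\sigma(v)\leq\sigma(p(v))$ and $v\in X$, so the property of $W$ is preserved.

Let $B$ be the set of edges not contained in a cluster. Its total cost is at most
\begin{equation}\label{cost}
10m+40m(1+\log\nu)\leq50m(1+\log\nu).
\end{equation}

\emph{Forest.} In each cluster $X$ with at least two vertices, take the tree given by \eqref{tree} for the graph $G[X]$ and the center $o$. Add the edge $op(o)$ for every cluster. Since this edge leads to a lower layer or to $R$, we obtain a forest $F$ with root set $R$. Each $G[X]$ has fewer than $\nu/2=m/q$ edges, which proves the first estimate.

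The path from $v\in V_i$ to its root visits at most one cluster in each layer $V_j$, $j\leq i$. By \eqref{tree} and \eqref{radius}, it has length at most $a_j$ in that cluster, and it leaves by an edge of length at most $\frac54a_j$. Therefore $h(v)\leq\frac94\sum_{j\leq i}a_j\leq12D(v)$, and the second estimate follows from \eqref{cost}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{unweighted}]
The bound $Cm$ is given by \eqref{tree}, and it implies the other bound if $t<12$. For $t\geq12$, let $q=\lfloor t/12\rfloor$ and take $F,B$ from Proposition~\ref{decomposition}. Proposition~\ref{selection}, applied to \eqref{model} with $S=600m(1+\log\nu)$, gives a set $J$ of at most $t$ edges with
\[
\cE_B\leq\frac{4S}q\cE_F+\frac{4m}q\cE_J.
\]
The set $A=F\cup J$ has at most $n-1+t$ elements, and
\[
\cE_G=\cE_{E\setminus B}+\cE_B\leq2416\,\frac mq\Big(1+\log\frac{2m}q\Big)\cE_A.\qedhere
\]
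\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}, upper bound in \eqref{main_sub}]
By \eqref{bss}, we may assume that $m\leq4n$, at the price of a factor $9$. We take $H=G$ if $t>m$, and apply Theorem~\ref{unweighted} otherwise.
\end{proof}

When new edges are allowed, we add to the forest a sparse graph on a small set of vertices, as is done for cuts in \cite{Ma}. The following lemma provides this set.

\begin{lemma}\label{dirichlet}
For $F$ as in Proposition~\ref{forest}, there exists $R\subset V$ with $|R|\leq9m/K$ such that $\cE_G(x)\leq8K\cE_F(x)$ whenever $x$ vanishes on $R$.
\end{lemma}

\begin{proof}
If functions $x^j$ have disjoint supports, an edge meets at most two of them, so
\begin{equation}\label{disjoint}
\cE_A\Big(\sum_jx^j\Big)\leq2\sum_j\cE_A(x^j),\qquad A\subset E.
\end{equation}
Root the trees of $F$, start with $R=\emptyset$, and visit the vertices, children before parents. At $v$, let $X_v$ consist of $v$ and of its descendants joined to $v$ by a path of $F$ avoiding the current set $R$. Add $v$ to $R$ if $X_v$ supports a function $x^v$ with $1=\cE_G(x^v)>4K\cE_F(x^v)$.

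At the end, each component of $F-R$ is a set $X_v$ with $v\notin R$. If $x$ vanishes on $R$, its restrictions $x^j$ to these components satisfy $\cE_G(x^j)\leq4K\cE_F(x^j)$ and $\sum_j\cE_F(x^j)=\cE_F(x)$. The inequality follows from \eqref{disjoint}.

It remains to bound $|R|$. The functions $x^v$, $v\in R$, have disjoint supports. Their Gram matrix for $\cE_G$ has unit diagonal, and eigenvalues in $[0,2]$ by \eqref{disjoint}. At least $|R|/3$ eigenvalues are thus at least $1/2$. For $a\neq0$ in the span of the corresponding eigenvectors, the function $x=\sum_va_vx^v$ satisfies
\[
\cE_G(x)\geq|a|^2/2>K\cE_F(x),
\]
again by \eqref{disjoint}. On the other hand, \eqref{galerkin} gives $\cE_G(x)\leq K\cE_F(x)$ if $x$ is $\cE_G$-orthogonal to the functions that are constant on each tree. Global constants impose no condition, so this is a subspace of codimension less than $3m/K$. Hence $|R|/3\leq3m/K$.
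\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}, upper bound in \eqref{main_all}]
Assume again that $m\leq4n$, and take $F$ and $R$ as above with $K=144n/t$, so that $4|R|\leq t$. Schur complements of Laplacians are Laplacians, so
\[
\cE_\Gamma(x)=\min\{\cE_G(g)+K\cE_F(g):\ g=x\text{ on }R\}
\]
is the energy of a weighted graph $\Gamma$ on $R$, without edges if $|R|\leq1$. The choice $g=x$ shows that $\cE_\Gamma\leq2K\cE_G$. For a minimizer $g$, Lemma~\ref{dirichlet} applies to $x-g$, and
\[
\cE_G(x)\leq2\cE_G(g)+16K\cE_F(x-g)\leq32\big(\cE_\Gamma(x)+K\cE_F(x)\big).
\]
By \eqref{bss}, there is a graph $\Gamma'$ with at most $t$ edges such that $\cE_{\Gamma'}\leq\cE_\Gamma\leq9\cE_{\Gamma'}$. The graph $H$ with energy $\frac13(\cE_F+\cE_{\Gamma'}/K)$ has at most $n-1+t$ edges, and $\cE_H\leq\cE_G\leq864K\cE_H$.
\end{proof}

\section{Lower bounds}\label{sec_lower}

Both lower bounds are attained on an expander whose small subgraphs have few cycles. As $\kappa\geq1$, we may assume that $n$ is large and that $k\geq2$.

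\begin{lemma}\label{expander}
For all large $n$, there is a graph $G$ on $n$ vertices, with degrees and weighted degrees at most $4$, such that:
\begin{itemize}
\item[(i)] if $x$ takes each of the values $0$ and $1$ on at least $\alpha n$ vertices, then $\cE_G(x)\geq\alpha n/4$;
\item[(ii)] for $1\leq s<n$, any $s$ vertices span at most $s+4s/\log(n/s)$ edges.
\end{itemize}
\end{lemma}

\begin{proof}
Join each vertex to its images under two independent uniform permutations. By Friedman's theorem \cite[Theorem 1.1]{Fr}, for any fixed $\eps>0$, the second adjacency eigenvalue of this $4$-regular multigraph is at most $2\sqrt3+\eps$ with probability tending to $1$. Delete the loops, and merge parallel edges by adding their weights. Since $2\sqrt3<7/2$, we get $\cE_G(x)\geq\frac12\sum_v(x_v-\bar x)^2$, where $\bar x$ is the mean of $x$. This implies (i).

The probability that some $s$ vertices span at least $s+j$ edges is at most
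\[
\binom ns\binom{2s}{s+j}\Big(\frac sn\Big)^{s+j}\leq(4\mathrm e)^s\Big(\frac sn\Big)^j.
\]
For the least integer $j>4s/\log(n/s)$, this is at most $5^{-s}$. So (ii) fails with probability at most $1/4$.
\end{proof}

Fix this graph, and let $H$ satisfy \eqref{approx} with at most $n-1+t$ edges. Testing \eqref{approx} on the indicator of a vertex shows that the weighted degrees of $H$, and hence its weights, are at most $4$. Recall that every tree has a centroid, a vertex whose removal leaves components with at most half of the vertices.

\begin{proof}[Proof of Theorem~\ref{main}, lower bound in \eqref{main_all}]
Remove a centroid from a spanning tree of $H$. Some union $X$ of the resulting components has between $n/4$ and $n/2$ vertices. An edge of $H$ leaving $X$ either ends at the centroid or lies outside the tree. Hence $\cE_H(\mathbf 1_X)\leq4+4t$, whereas $\cE_G(\mathbf 1_X)\geq n/16$.
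\end{proof}

For subgraphs, we gain a factor $L=\log k$ by spreading the jumps of the test function along long paths. The abundance of such paths in locally sparse graphs was exploited in \cite{ABLT}. For $A\subset E$, let $\cD_A(x)=\sum_{e\in A}(\nabla_ex)^2$, and define the \emph{excess}
\[
\ex(A)=\max_{X\subset V}\big(|A[X]|-|X|\big)\geq0,
\]
where $A[X]$ is the set of edges of $A$ with both ends in $X$.

\begin{lemma}\label{smoothing}
Assume that $1\leq j=\ex(A)\leq t$, and let $N\geq2$ be an integer. There exists $A'\subset A$ with $\ex(A')\leq j/2$ and the following property. Any $x':V\to[0,1]$ can be modified on at most $n/N$ vertices into a function $x:V\to[0,1]$ such that
\[
\cD_A(x)\leq\cD_{A'}(x')+288Nj/L.
\]
\end{lemma}

\begin{proof}
The \emph{core} of $(V,A)$ is obtained by repeatedly deleting vertices of degree at most $1$. In a component of $(V,A)$ containing a cycle, the deleted vertices form trees, each hanging from one vertex of the core. The components of the core that are not cycles split into \emph{threads}. These are paths, possibly closed, whose ends have degree at least $3$ in the core and whose interior vertices have degree $2$. The core degrees $\delta_v$ satisfy $\sum_v(\delta_v-2)\leq2j$, so there are $\frac12\sum_{\delta_v\geq3}\delta_v\leq3j$ threads.

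Call a thread \emph{long} if it has $l\geq L/48$ edges, and choose a \emph{window} in it as follows. If $l<N$, take any single edge. Otherwise, split the thread into $N$ subpaths with at least $l/(2N)$ edges each. Take the one whose interior vertices, counted with their hanging trees, are the fewest. Every window has at least $L/(96N)$ edges, and the interiors of all windows, with their hanging trees, contain at most $n/N$ vertices. Let $A'$ be obtained by deleting one edge from each window.

Given $x'$, interpolate linearly along each window between the values at its ends, and extend by constants to the trees hanging from its interior. A window now contributes at most $96N/L$ to $\cD_A$, and these trees contribute nothing. All other edges belong to $A'$ and keep their contribution. This proves the energy estimate.

Suppose that $\ex(A')>0$, and let $X$ be a minimal set attaining it. Then $(X,A'[X])$ has minimum degree at least $2$, and none of its components is a cycle. It is therefore a union of entire threads, none of which is long. Hence
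\[
|X|<|A'[X]|\leq jL/16\leq\sqrt{nt}.
\]
So $\log(n/|X|)\geq L/2$, and Lemma~\ref{expander}(ii) gives $\ex(A')\leq8|X|/L\leq j/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}, lower bound in \eqref{main_sub}]
Let $A_0\subset E$ be the edge set of $H$. As $H$ is connected, $\ex(A_0)\leq t$. Applying Lemma~\ref{smoothing} with $N_i=\lceil64(3/2)^i\rceil$ for $i=0,1,\dots$ gives sets $A_0\supset A_1\supset\cdots$ with $\ex(A_i)\leq2^{-i}t$. We stop at a set $A_*$ of excess zero, each component of which has at most one cycle.

There is a set $X$ with $n/10\leq|X|\leq n/2$ and $\cD_{A_*}(\mathbf 1_X)\leq2$. Indeed, if all components have at most $n/2$ vertices, a union of components will do. Otherwise, take a spanning tree of the largest component, and let $X$ be the largest of the at most four branches at a centroid.

Starting from $\mathbf 1_X$, perform the modifications of Lemma~\ref{smoothing} in reverse order. They affect at most $\sum_in/N_i<n/20$ vertices. The resulting function $x$ therefore satisfies $\cE_G(x)\geq n/80$, by Lemma~\ref{expander}(i), while
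\[
\cE_H(x)\leq4\cD_{A_0}(x)\leq8+\frac{1152\,t}L\sum_{i\geq0}2^{-i}N_i\leq C\Big(1+\frac tL\Big).
\]
We conclude that $\kappa\geq c\min(n,k\log k)$.
\end{proof}

\section{Numerical aspects}\label{sec_numerical}

Algorithm~\ref{algo} and the sparsification \eqref{bss} take polynomially many arithmetic operations. So does the clustering in Proposition~\ref{decomposition}, since only $O(n)$ values of $\xi$, and of each threshold $s$, need to be compared. In contrast, the problem in Proposition~\ref{forest} is not convex, and we do not claim that it can be solved efficiently. The bound $Cn$ in \eqref{main_sub} and the bound $Ck$ in \eqref{main_all} are thus existence results.

For the bound $Ck\log2k$, we can afford a logarithm inside the clusters. The next lemma uses the petals of \cite{AN}, with a slack depending on the volume, as in \cite{ABN}.

\begin{lemma}\label{petal}
Let $o\in V$ and $\Lambda=1+\log2m$. One can compute in polynomial time a spanning tree $T$ of $G$ with $\cE_G\leq1024\,m\Lambda\,\cE_T$ and $d_T(o,\cdot)\leq2d_G(o,\cdot)$.
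\end{lemma}

\begin{proof}
For a connected set $X$ with root $o$, put $\alpha=\alpha_X=(\vol X/2m)^{1/2}$. We construct recursively a spanning tree $T$ of $G[X]$ with
\begin{equation}\label{induction}
d_T(o,\cdot)\leq(1+\alpha)d_X(o,\cdot)\qquad\text{and}\qquad\cE_{G[X]}\leq1024\,m\Lambda\alpha\,\cE_T.
\end{equation}
Singletons are trivial. Otherwise, let $g=d_X(o,\cdot)$, and let $P$ be a shortest path from $o$ to a farthest vertex, of length $\Delta$. With $\eps=\alpha/8$, define
\[
\sigma(v)=\max_{u\in P}\big(g(v)-(1-\eps)g(u)-d_X(u,v)\big).
\]
This function is $2$-Lipschitz, equals $\eps g$ on $P$, and is non-decreasing along shortest paths from $o$. For $\eps\Delta/2<s<\eps\Delta$, split $X$ into the nonempty sets $Y=\{\sigma\leq s\}$ and $W=\{\sigma>s\}$, and let $\mu$ be the smaller of their volumes. By Lemma~\ref{sweep}, applied to $\sigma$ and $-\sigma$, we can choose $s$ so that
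\begin{equation}\label{petalcut}
\cut(s)\leq64\Lambda\mu/(\alpha\Delta).
\end{equation}
The set $Y$ is connected, with $d_Y(o,\cdot)=g$. Let $yz$ be the edge of $P$ from $Y$ to $W$, and $r$ its length. If $v\in W$ and $u$ attains the maximum in $\sigma(v)$, then $\sigma\geq\sigma(v)$ on a shortest path from $u$ to $v$. Hence $W$ is connected, and $d_W(z,v)\leq b:=g(u)-g(z)+d_X(u,v)$. Since $\eps g(y)\leq s<\eps g(z)$ and $\eps g(u)<2s$,
\begin{equation}\label{detour}
g(y)+r+b-g(v)=\eps g(u)-\sigma(v)\leq\eps\min\big(r+b,\ g(y)+r\big).
\end{equation}
Let $T$ consist of the edge $yz$ and of the trees constructed for $(Y,o)$ and $(W,z)$. The first part of \eqref{induction} is clear on $Y$. For $v\in W$,
\[
d_T(o,v)\leq(1+\alpha_Y)g(y)+r+(1+\alpha_W)b.
\]
The smaller of $1+\alpha_Y$ and $1+\alpha_W$ is at most $1+\alpha/\sqrt2\leq(1-\eps)(1+\alpha)$, so \eqref{detour} bounds the right-hand side by $(1+\alpha)g(v)$.

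In particular, $T$ has diameter at most $4\Delta$. As $(x_u-x_v)^2\leq d_T(u,v)\cE_T(x)$, inequality \eqref{petalcut} bounds the energy of the edges between $Y$ and $W$ by $256\Lambda\mu\alpha^{-1}\cE_T$. The second part of \eqref{induction} now follows from
\[
\max(\alpha_Y,\alpha_W)=\Big(\alpha^2-\frac\mu{2m}\Big)^{1/2}\leq\alpha-\frac\mu{4m\alpha}.
\]
There are $n-1$ splits in total, each computable in polynomial time.
\end{proof}

With these trees in the clusters, the first estimate of Proposition~\ref{decomposition} becomes $\cE_{E\setminus B}\leq512\,\nu(1+\log\nu)\cE_F$, and the second is unchanged. For $t<12$, we apply Lemma~\ref{petal} to the whole graph. A reweighted subgraph with at most $n-1+t$ edges and $\kappa\leq Ck\log2k$ can therefore be computed deterministically in polynomial time. By \eqref{main_sub}, this is the optimal order whenever $t\geq\log n$.

\begin{thebibliography}{CDKU26}

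\bibitem[ABLT06]{ABLT} S. Arora, B. Bollob\'as, L. Lov\'asz, and I. Tourlakis. Proving integrality gaps without knowing the linear program. \emph{Theory Comput.}, 2, 2006.

\bibitem[ABN15]{ABN} I. Abraham, Y. Bartal, and O. Neiman. Embedding metrics into ultrametrics and graphs into spanning trees with constant average distortion. \emph{SIAM J. Comput.}, 44, 2015.

\bibitem[AN19]{AN} I. Abraham and O. Neiman. Using petal-decompositions to build a low stretch spanning tree. \emph{SIAM J. Comput.}, 48, 2019.

\bibitem[BSS12]{BSS} J. Batson, D. A. Spielman, and N. Srivastava. Twice-Ramanujan sparsifiers. \emph{SIAM J. Comput.}, 41, 2012.

\bibitem[CD23]{CD} A. Chkifa and M. Dolbeault. Randomized least-squares with minimal oversampling and interpolation in general spaces. arXiv:2306.07435, 2023.

\bibitem[CDKU26]{CDKU} A. Chkifa, M. Dolbeault, D. Krieg, and M. Ullrich. Constructive discretization and approximation in reproducing kernel Hilbert spaces. arXiv:2602.18719, 2026.

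\bibitem[CKR05]{CKR} G. Calinescu, H. Karloff, and Y. Rabani. Approximation algorithms for the 0-extension problem. \emph{SIAM J. Comput.}, 34, 2005.

\bibitem[DKU23]{DKU} M. Dolbeault, D. Krieg, and M. Ullrich. A sharp upper bound for sampling numbers in $L_2$. \emph{Appl. Comput. Harmon. Anal.}, 63, 2023.

\bibitem[EEST08]{EEST} M. Elkin, Y. Emek, D. A. Spielman, and S.-H. Teng. Lower-stretch spanning trees. \emph{SIAM J. Comput.}, 38, 2008.

\bibitem[Fri08]{Fr} J. Friedman. A proof of Alon's second eigenvalue conjecture and related problems. \emph{Mem. Amer. Math. Soc.}, 195, 2008.

\bibitem[Gil67]{Gi} E. N. Gilbert. Minimum cost communication networks. \emph{Bell System Tech. J.}, 46, 1967.

\bibitem[JS21]{JS} A. Jambulapati and A. Sidford. Ultrasparse ultrasparsifiers and faster Laplacian system solvers. In \emph{Proc. SODA}, 2021.

\bibitem[KMP14]{KMP} I. Koutis, G. L. Miller, and R. Peng. Approaching optimality for solving SDD linear systems. \emph{SIAM J. Comput.}, 43, 2014.

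\bibitem[KMST10]{KMST} A. Kolla, Y. Makarychev, A. Saberi, and S.-H. Teng. Subgraph sparsification and nearly optimal ultrasparsifiers. In \emph{Proc. STOC}, 2010.

\bibitem[LR99]{LR} T. Leighton and S. Rao. Multicommodity max-flow min-cut theorems and their use in designing approximation algorithms. \emph{J. ACM}, 46, 1999.

\bibitem[Mad10]{Ma} A. Madry. Fast approximation algorithms for cut-based problems in undirected graphs. In \emph{Proc. FOCS}, 2010.

\bibitem[ST14]{ST} D. A. Spielman and S.-H. Teng. Nearly linear time algorithms for preconditioning and solving symmetric, diagonally dominant linear systems. \emph{SIAM J. Matrix Anal. Appl.}, 35, 2014.

\end{thebibliography}
\end{document}
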